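# Extended states for the vertex reinforced jump process on non-amenable graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sabot and Zeng asked whether transience of the vertex reinforced jump process goes together with extended states at the bottom of the spectrum of its random Schrödinger operator. On every non-amenable Cayley graph, and throughout the transient phase, we prove that this operator has continuous spectrum in each neighbourhood of zero. If the graph is hyperbolic, it has absolutely continuous spectrum there. The proof uses neither a small parameter nor a tree structure. On Galton-Watson trees with bounded offspring the converse also holds, critical point included.

## 1 Introduction and results

Let $\mathcal G$ be a connected graph with vertex set $V$, root $\rho$ and degrees at most $\Delta$, and fix $W>0$. The vertex reinforced jump process (VRJP) $(Y_t)$ starts from $\rho$ and moves to each neighbour $y$ of its position at rate $W(1+\int_0^t\mathbf 1_{Y_s=y}\,ds)$. After a linear time change, this is the process VRJP$(c)$ of [7] with $W=c^2$.

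On trees its phase transition is explicit. Let $A$ be inverse Gaussian with mean $1$ and shape $W$, and put $\mu=\mathbb E\sqrt A$.

**Theorem A (Basdevant & Singh [3]).** *On a Galton-Watson tree with offspring law $(q_k)$ of mean $b>1$, the VRJP is a.s. recurrent if and only if $b\mu\le1$.*

Chen and Zeng [7] studied the transient regime on trees without leaves, in the time scale where the VRJP is a mixture of Markov processes [17]. They found that the speed can vanish, but that the displacement is then a power of time with exponent larger than $1/2$. We show that escaping faster than diffusively has a spectral consequence, on a much larger class of graphs.

The operator in question, introduced in [18, 19], is
$$(Hg)(x)=2\beta_xg(x)-W\sum_{y\sim x}g(y),$$
where $\beta$ is the $1$-dependent potential recalled in Section 2. It is nonnegative, and it has a positive generalized eigenfunction $\psi$ at energy $0$ when the VRJP is transient. Sabot and Zeng [19] single out as the most important open question whether transience coincides with the existence of extended states at the bottom of the spectrum of $H$.

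Published work on $H$ includes pure point spectrum for small $W$ [8] and estimates on the density of states [9]. For i.i.d. potentials, absolutely continuous spectrum is known on regular trees [10, 1], on the hyperbolic square lattice [4], and at weak disorder on $\mathbb Z^d$, $d\ge3$ [13]. These results do not cover $H$. Its potential is dependent, its one-site conditional laws live on random half-lines, and the question concerns the spectral edge for all $W$ down to the critical point.

**Theorem 1.** *Let $\mathcal G$ be a Cayley graph of a non-amenable group or, more generally, an ergodic non-amenable unimodular random graph of bounded degree. Suppose that the VRJP is a.s. transient. Then a.s., for every $\varepsilon>0$:*

1. *$H$ has continuous spectrum in $(0,\varepsilon)$;*
2. *if $\mathcal G$ is Gromov hyperbolic, $H$ has absolutely continuous spectrum in $(0,\varepsilon)$.*

The transience assumption is sharp on the trees of [3, 7].

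**Theorem 2.** *Let $T$ be a Galton-Watson tree with bounded offspring and mean $b>1$.*

1. *If $b\mu>1$, then a.s. on $\{T\text{ infinite}\}$, $H$ has absolutely continuous spectrum in every interval $(0,\varepsilon)$.*
2. *If $b\mu\le1$, there is $\varepsilon>0$ such that a.s. the spectrum of $H$ in $[0,\varepsilon)$ is pure point.*

**Remarks.** (a) A non-amenable Cayley graph contains a tree with positive Cheeger constant [6]. By [12] and monotonicity [14], the VRJP is therefore transient for large $W$. The localization argument of [8] for small $W$ needs only bounded degrees. So $H$ has an Anderson transition on every such graph. This remark is not used below.

(b) Our method says nothing about $\mathbb Z^d$. We prove the converse of Theorem 1 only on trees, and we do not claim that the spectrum is purely continuous on an interval.

The proof of Theorem 1 compares the Green function on the two sides of $0$. Without extended states, resonances prevent it from exceeding, at positive energies, the transition probabilities of an auxiliary walk. The use of resonances is due to Aizenman and Warzel [1, 2]; we need only a first moment version. A harmonic measure estimate then forces an extra decay rate of order $\sqrt\lambda$ at energy $-\lambda$, as for a diffusion. Transience gives a rate $o(\sqrt\lambda)$, a contradiction.

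Section 2 recalls the potential. Sections 3 and 4 prove Theorems 1 and 2. Four technical lemmas are proved in the appendices.

## 2 The random Schrödinger operator

### 2.1 The potential and its Green function

Write $H_U$ for the restriction of $H$ to $U\subset V$. For $z\notin[0,\infty)$ let $G(x,y;z)=(H-z)^{-1}(x,y)$. For $E>0$, $G(x,y;E)$ denotes the boundary value at $E+i0$, which exists for a.e. $E$.

**Theorem B ([18, 11, 19]).** *For $U$ finite and $\eta\in\mathbb R_+^U$, the measure*
$$\nu_U^\eta(d\beta)=\mathbf 1_{H_U>0}\Big(\frac2\pi\Big)^{|U|/2}e^{-\frac12\langle1,H_U1\rangle-\frac12\langle\eta,H_U^{-1}\eta\rangle+\langle\eta,1\rangle}\frac{d\beta}{\sqrt{\det H_U}}$$
*is a probability. For $s\in\mathbb R_+^U$ and $\theta_x=\sqrt{1+s_x}$,*
$$\int e^{-\langle s,\beta\rangle}d\nu_U^\eta=\prod_{x\in U}\frac{e^{-\eta(x)(\theta_x-1)}}{\theta_x}\prod_{\{x,y\}\subset U,\ x\sim y}e^{-W(\theta_x\theta_y-1)}.\tag{1}$$
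*The potential $\beta$ is the unique field on $V$ with marginals $\nu_U^{\eta^U}$, where $\eta^U(x)=W\#\{y\notin U:y\sim x\}$. It is $1$-dependent and $H\ge0$. As $U\uparrow V$, $H_U^{-1}(x,y)$ increases to $G(x,y;0):=\lim_{\lambda\downarrow0}G(x,y;-\lambda)<\infty$. The martingale $\psi_U=H_U^{-1}\eta^U$ converges a.s. to a solution of $H\psi=0$. The VRJP is a.s. transient if and only if $\psi>0$ a.s., and a.s. recurrent if and only if $\psi=0$ a.s.*

Fix $x\in V$, with set of neighbours $N_x$, and define
$$\Sigma_x(z)=W^2\langle\mathbf 1_{N_x},(H_{V\setminus x}-z)^{-1}\mathbf 1_{N_x}\rangle,\qquad\varphi_x=\mathbf 1_x+W(H_{V\setminus x}-z)^{-1}\mathbf 1_{N_x}.$$
For $x\ne\rho$ let also $a_x=(H_{V\setminus x}-z)^{-1}\mathbf 1_\rho$. None of these depends on $\beta_x$, and
$$G(x,x)=\frac1{2\beta_x-z-\Sigma_x},\qquad G(\cdot,x)=G(x,x)\varphi_x,\qquad G(\cdot,\rho)=a_x+G(\rho,x)\varphi_x.\tag{2}$$
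Moreover $\operatorname{Im}(z+\Sigma_x)=\|\varphi_x\|^2\operatorname{Im}z$, and $\|\varphi_x(E+i\delta)\|$ increases as $\delta\downarrow0$.

We need the law of one site given the others. Under $\nu_U^\eta$ put $\gamma=1/H_U^{-1}(x,x)$ and $\check\eta=\gamma\,(H_U^{-1}\eta)(x)$. By the Schur complement formula, $2\beta_x-\gamma$ and $\check\eta\ge\eta(x)$ do not depend on $\beta_x$. Given the other sites, $\gamma$ has density
$$g_{\check\eta}(\gamma)=(2\pi\gamma)^{-1/2}e^{-(\gamma-\check\eta)^2/2\gamma},\qquad\gamma>0.$$
So if $\check\eta>0$, then $(H_U^{-1}\eta)(x)$ is conditionally inverse Gaussian with mean $1$ and shape $\check\eta$. Letting $U\uparrow V$, martingale convergence gives, with $\eta_x:=\psi(x)/G(x,x;0)$:
$$\text{given }(\beta_y)_{y\ne x},\ \ \eta_x\text{ is determined and }2\beta_x-\Sigma_x(0)\text{ has density }g_{\eta_x}.\tag{3}$$

### 2.2 Unimodular graphs and notations

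An infinite random rooted graph is *unimodular* if it satisfies the mass transport principle $\mathbb E\sum_xF(\rho,x)=\mathbb E\sum_xF(x,\rho)$; see [21]. We call it *non-amenable* if there is $\iota>0$ such that every invariant random partition of $V$ into finite sets cuts, on average, at least $\iota$ edges at $\rho$. This covers Cayley graphs of non-amenable groups, and unimodular trees of mean degree larger than $2$.

The environment $\omega$ consists of $\mathcal G$, $\beta$ and some auxiliary i.i.d. marks. Its law is $\mathbb P$. Given $\mathcal G$, the marks have finite range of dependence, so $\omega$ is ergodic when $\mathcal G$ is.

We write $|x|=d(\rho,x)$ and $(x\cdot y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$. The graph is *hyperbolic* if, for some $\delta_0$ and all vertices,
$$(x\cdot x')_w\ge\min\{(x\cdot y)_w,(x'\cdot y)_w\}-\delta_0.\tag{4}$$

## 3 Extended states when transient

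In this section $\mathcal G$ is as in Theorem 1 and $\psi>0$ a.s.

### 3.1 The auxiliary ballistic process

We do not assume that $\psi$ is square integrable, so we regularize it. The next three lemmas are proved in Appendix A.

**Lemma 1.** *We have $\mathbb E\psi(\rho)=1$. For each $h\in(0,1]$ there is an invariant random function $f>0$ such that*
$$Hf\le h,\qquad\mathbb Ef(\rho)=1,\qquad\mathbb P(f(\rho)\le a)\le2\mathbb P(\psi(\rho)\le2a)\quad(a>0).$$
*Moreover $M:=\mathbb Ef(\rho)^2$ is finite, and $hM\to0$ as $h\to0$.*

**Lemma 2.** *There are $\kappa>0$ and an invariant random set $\mathcal K$ such that $\mathbb P(\rho\in\mathcal K)>0$ and $H\ge\kappa\mathbf 1_{\mathcal K}$.*

**Lemma 3.** *There is $c_0>0$ such that a.s., for all but finitely many $x$ and all $r\in(0,1]$,*
$$G(\rho,x;-r)\le e^{-c_0r|x|}\,G(\rho,x;-r/2).$$

Given $\omega$, let $P^\omega$ be the law of the Markov process $X$ started from $\rho$ with jump rates $Wf(y)/f(x)$. Let $\mathbb Q$ be the joint law of $(\omega,X)$ when $\mathbb P$ is biased by $f(\rho)^2/M$. By mass transport, the mean jump rate under $\mathbb Q$ is at most $W\Delta$, so there is no explosion. The environment seen from $X_t$ is stationary, reversible and ergodic under $\mathbb Q$. "With high probability" (w.h.p.) means with $\mathbb Q$-probability tending to $1$ as $t\to\infty$.

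Put
$$q_t(x)=\frac{f(\rho)^2}{M}P^\omega(X_t=x),\qquad u_t(z)=\frac1{|X_t|}\log\frac{|G(\rho,X_t;z)|}{q_t(X_t)}.$$
Both $q_t(X_t)$ and $u_t$ are unchanged when the roles of $\rho$ and $X_t$ are exchanged. For every environment-dependent $F\ge0$,
$$\mathbb Q\big(F(X_t)\ge q_t(X_t)\big)=\mathbb E\sum_xq_t(x)\mathbf 1_{F(x)\ge q_t(x)}\le\mathbb E\sum_xF(x).\tag{5}$$

**Proposition 1.** *There is $c_1>0$ such that the following holds for all small $h$, with $\lambda=h/M$. In probability, $|X_t|/t\to v\ge c_1/M$. For fixed $r\in(0,1]$, w.h.p.:*

- *(a) $u_t(-\lambda)\ge-4h/c_1$;*
- *(b) $u_t(z)\le-c_0r/2$ whenever $\operatorname{Re}z=-r$;*
- *(c) $q_t(X_t)\ge e^{-C_0|X_t|}$, where $C_0=1+\log\Delta$.*

*Proof.* The limit $v$ exists by Kingman's theorem. The $\mathbb Q$-mean of $h/f(\rho)$ is $\lambda$, so by the ergodic theorem the event
$$\mathcal E_t=\Big\{\int_0^t\frac{h\,ds}{f(X_s)}\le\tfrac32\lambda t,\quad\int_0^t\mathbf 1_{\mathcal K}(X_s)\,ds\ge\tfrac t2\,\mathbb Q(\rho\in\mathcal K)\Big\}$$
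holds w.h.p. Hence w.h.p. the endpoint $x=X_t$ satisfies $P^\omega(\mathcal E_t,X_t=x)\ge\frac12P^\omega(X_t=x)$. For $a\in\{0,\kappa\}$, the Feynman-Kac formula reads
$$e^{-t(H-a\mathbf 1_{\mathcal K})}(\rho,x)=\frac{f(\rho)}{f(x)}E^\omega\Big[\exp\int_0^t\Big(a\mathbf 1_{\mathcal K}-\frac{Hf}f\Big)(X_s)\,ds\,;\,X_t=x\Big].\tag{6}$$

Take $a=\kappa$. The left side is at most $1$ by Lemma 2. By Lemma 1, $\mathbb Q(\rho\in\mathcal K)\ge c/M$ with $c>0$ independent of $h$. By stationarity, $f(X_t)$ is tight. So for small $h$, w.h.p. the endpoint has $P^\omega$-probability at most $e^{-c't/M}$, with $c'>0$ independent of $h$. A ball of radius $n$ has at most $\Delta^{n+1}$ vertices, whence $v\log\Delta\ge c'/M$.

Take $a=0$ and integrate the heat kernel over $[t,t+1]$:
$$G(\rho,x;-\lambda)\ge e^{-\lambda(t+1)-2\beta_x}\,e^{-tH}(\rho,x).$$
With (6) this gives $G(\rho,X_t;-\lambda)\ge e^{-3\lambda t}q_t(X_t)$ w.h.p. Since $\lambda/v\le h/c_1$, (a) follows.

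As $\psi>0$ and $H\psi=0$, we have $\sum_xG(\rho,x;-r/2)\psi(x)\le2\psi(\rho)/r$. By (5) and tightness of $1/\psi(X_t)$, w.h.p. $G(\rho,X_t;-r/2)\le t^2q_t(X_t)$. Now (b) follows from Lemma 3 and $|G(\rho,x;z)|\le G(\rho,x;\operatorname{Re}z)$.

For (c), apply (5) to $F(x)=e^{-C_0|x|}\mathbf 1_{|x|\ge n_0}$ with $n_0$ large. ∎

Note that $h=\sqrt{hM}\sqrt\lambda$. So the lower bound in (a) is $o(\sqrt\lambda)$ as $h\to0$.

### 3.2 Resonances

Fix $\varepsilon>0$. We shall derive a contradiction from each of the following assumptions.

- **(P)** A.s. the spectrum of $H$ in $(0,\varepsilon)$ is pure point.
- **(S)** $\mathcal G$ is hyperbolic, and a.s. the spectrum of $H$ in $(0,\varepsilon)$ is singular.

In both cases, (2) shows that $\Sigma_x(E+i0)$ is real for a.e. $E\in(0,\varepsilon)$.

By (3), only values of $2\beta_x$ above $\Sigma_x(0)$ are available to create a resonance at $x$. Accordingly, call $E>0$ *admissible at $x$* if $\Sigma_x(E+i0)$ exists and $|\Sigma_x(E+i0)-\Sigma_x(0)|\le E/2$. The first lemma is the Simon-Wolff argument [20] on a half-line.

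**Lemma 4.** *Under (P), a.s., $\sup_{\delta>0}\|\varphi_x(E+i\delta)\|<\infty$ for a.e. $E\in(0,\varepsilon)$ admissible at $x$.*

*Proof.* Freeze the other sites, and let $m_y$ be the spectral measure of $\mathbf 1_x$ when $2\beta_x=y$. Let $\mathcal N\subset(0,\varepsilon)$ be the set where the supremum is infinite; it does not depend on $y$. Since
$$m_y(\{E\})=\lim_{\delta\downarrow0}\delta\operatorname{Im}G(x,x;E+i\delta)\le\lim_{\delta\downarrow0}\|\varphi_x(E+i\delta)\|^{-2},$$
no $m_y$ has an atom in $\mathcal N$. By (P) and (3), $m_y(\mathcal N)=0$ for a.e. $y>\Sigma_x(0)$.

By (2), the Poisson integral at $z$ of the measure $\int_{\Sigma_x(0)}^\infty m_y\,dy$ is $1/\pi$ times the angle under which $(\Sigma_x(0),\infty)$ is seen from $z+\Sigma_x(z)$. So this measure has a bounded density, which is at least $1/2$ at a.e. admissible $E$. It vanishes on $\mathcal N$, and the claim follows. ∎

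Next, fix $z=E+i\delta$ with $E,\delta>0$, a constant $L\ge2$, and sets $S_x\subset V$ depending only on $(\mathcal G,\rho,x)$. Let
$$w_x=\min\Big\{\frac{|\varphi_x(\rho)|}{4L^2},\frac E6\Big\}.$$
Let $\mathcal R_x$ be the event, not depending on $\beta_x$, that

- (i) $\|a_x\|\le L\|\varphi_x\|$, $\ \|\varphi_x\|\le L\|\varphi_x\mathbf 1_{S_x}\|$ and $\eta_x\le L$;
- (ii) $|\Sigma_x(z)-\Sigma_x(0)|\le2E/3$ and $\operatorname{Im}(z+\Sigma_x(z))\le w_x$.

**Lemma 5.** *If every vertex lies in at most $N_n$ of the sets $S_x$ with $|x|=n$, then*
$$\mathbb E\sum_{|x|=n}w_x\mathbf 1_{\mathcal R_x}\le C(E,L)\,N_n,$$
*uniformly in $\delta$.*

*Proof.* On $\mathcal R_x$, consider the event $|2\beta_x-\operatorname{Re}(z+\Sigma_x(z))|\le w_x$. It involves only values of $2\beta_x-\Sigma_x(0)$ in $[E/6,2E]$. By (3), its conditional probability given the other sites is at least $c(E,L)w_x$.

When it occurs and $w_x>0$, we have $|G(x,x)|\ge1/(2w_x)$, so $|G(\rho,x)|\ge2L^2$. Then $\|a_x\|\le|G(\rho,x)|\,\|\varphi_x\|/(2L)$, and the last identity in (2) yields
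$$\frac{\|G(\cdot,\rho)\mathbf 1_{S_x}\|^2}{\|G(\cdot,\rho)\|^2}\ge\frac1{16L^2}.$$
In every environment, the sum of these ratios over $|x|=n$ is at most $N_n$. Take expectations. ∎

**Proposition 2.** *Assume (P) or (S). Fix $h$ as in Proposition 1 and $\alpha,K>0$. Let $\mathcal B_t(E)$ be the event that*

- *$E$ is admissible at $\rho$ and at $X_t$,*
- *$|G(x,y;E)|\le K$ for all $x,y\in\{\rho,X_t\}$,*
- *$u_t(E)>\alpha$.*

*Then $\mathbb Q(\mathcal B_t(E))\to0$ for a.e. $E\in(0,\varepsilon)$.*

*Proof.* By Fubini's theorem, we may fix $E$ such that a.s. all boundary values exist and are real and, under (P), the conclusion of Lemma 4 holds.

*Choice of the sets.* Under (P), take $S_x=\{x\}$, so that $N_n=1$. Under (S), take the shadow
$$S_x=\{y:(\rho\cdot y)_x\le\alpha'|x|\},\qquad\alpha'=\frac{\alpha}{4\log\Delta}.$$
If $y\in S_x\cap S_{x'}$ and $|x|=|x'|=n$, then $(x\cdot y)_\rho$ and $(x'\cdot y)_\rho$ are at least $(1-\alpha')n$. By (4), $d(x,x')\le2\alpha'n+2\delta_0$. In both cases, then, $N_n\le Ce^{\alpha n/2}$.

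We claim that, with $x=X_t$ and $z=E+i\delta$,
$$\lim_{L\to\infty}\limsup_{t\to\infty}\ \sup_{\delta>0}\ \mathbb Q\big(E\text{ admissible at }x,\ \|\varphi_x\|>L\|\varphi_x\mathbf 1_{S_x}\|\big)=0.\tag{7}$$
Under (P) this follows from Lemma 4 and stationarity, because $\varphi_x(x)=1$.

Under (S), let $\pi_x=|\varphi_x|^2/\|\varphi_x\|^2$. The event in (7) implies $\pi_x(S_x^c)\ge1/2$. By reversibility, its probability is at most twice the $\mathbb Q$-mean of
$$\sum_y\pi_\rho(y)\,P^\omega\big((X_t\cdot y)_\rho>\alpha'|X_t|\big).$$
Let $X'$ be a conditionally independent copy of $X$. By (4), for every $R$,
$$\sup_yP^\omega\big((X_t\cdot y)_\rho>R\big)^2\le P^\omega\big((X_t\cdot X'_t)_\rho>R-\delta_0\big).$$
By stationarity and reversibility, $d(X_t,X'_t)$ has the law of $|X_{2t}|$. Hence $(X_t\cdot X'_t)_\rho/t\to0$ in probability. Taking $R=\alpha'vt/2$ proves (7).

*First moment bound.* The event $\mathcal B_t(E)$ is symmetric in $\rho$ and $X_t$. So for each $\delta$,
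$$\mathbb Q(\mathcal B_t(E))\le2\,\mathbb Q\big(\mathcal B_t(E),\ \|G(\cdot,\rho;z)\|\le\|G(\cdot,X_t;z)\|\big).$$
Fix $t$ and $L\ge3K$, and write $x=X_t$. On the event on the right, for $\delta$ below a positive random threshold, (2) gives
$$\|a_x\|\le\big(|G(x,x;z)|+|G(\rho,x;z)|\big)\|\varphi_x\|\le L\|\varphi_x\|,$$
$$w_x\ge c\,|G(\rho,x;E)|\ge c\,e^{\alpha|x|}q_t(x),$$
with $c=c(E,K,L)>0$. For such $\delta$, condition (ii) holds as well, since $E$ is admissible and $\Sigma_x(E+i0)$ is real.

Therefore, up to the event in (7), the event $\{\eta_x>L\}$, and an event whose probability vanishes as $\delta\to0$, we have $w_x\mathbf 1_{\mathcal R_x}\ge ce^{\alpha|x|}q_t(x)$. By (5) and Lemma 5, this last event has probability at most
$$\mathbb Q(|X_t|<n_0)+C\sum_{n\ge n_0}e^{-\alpha n/2},$$
uniformly in $\delta$. Let $\delta\to0$, then $t\to\infty$, then $n_0\to\infty$, and finally $L\to\infty$. ∎

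### 3.3 From positive to negative energies

For $0<\lambda<r$, let $\varpi$ be the harmonic measure, seen from $-\lambda$, of
$$\Omega=\{\operatorname{Re}z>-r\}\setminus[0,\infty).$$
We identify the two sides of the slit, on which $|G|$ takes the same values. Let $\ell$ be the mass of the line $\{\operatorname{Re}z=-r\}$.

**Lemma 6.** *The measure $\varpi$ is absolutely continuous on the slit, and*
$$\ell\ge\tfrac12\sqrt{\lambda/r},\qquad\varpi([\varepsilon,\infty))\le(r/\varepsilon)^2\ell.$$
*Moreover, for all $x,y\in V$,*
$$\int|G(x,y;z)|^{1/4}d\varpi\le3\lambda^{-1/4},\qquad\log G(x,y;-\lambda)\le\int\log|G(x,y;z)|\,d\varpi.$$

*Proof.* The map $w\mapsto r(\cos w-1)$ sends the strip $0<\operatorname{Re}w<\pi/2$ conformally onto $\Omega$, and the imaginary axis onto the slit. The preimage of $-\lambda$ is $a=\arccos(1-\lambda/r)\ge\sqrt{2\lambda/r}$, and $\ell=2a/\pi$. With $\cosh B=1+\varepsilon/r$, the Poisson kernel of the strip gives
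$$\varpi([\varepsilon,\infty))=\frac2\pi\int_B^\infty\frac{\sin2a\,ds}{\cosh2s-\cos2a}\le\ell\,(\coth B-1)\le\frac{\ell}{\sinh^2B}\le\frac{r^2}{\varepsilon^2}\,\ell.$$

For a unit vector $\xi$, the function $F=\langle\xi,(H-z)^{-1}\xi\rangle$ omits $(-\infty,0]$ on $\Omega$. Hence $|F|^{1/4}\le\sqrt2\operatorname{Re}F^{1/4}$. By polarization, $|G(x,y;\cdot)|^{1/4}$ has a harmonic majorant whose value at $-\lambda$ is at most $3\lambda^{-1/4}$. So $G(x,y;\cdot)$ is in the Hardy class $H^{1/4}(\Omega)$, and both inequalities follow. ∎

**Lemma 7.** *Let $\mathcal A_x=\{\Sigma_x(0)\le\zeta\}$ with $\zeta>0$. On $\mathcal A_x$, the energies that are not admissible at $x$ have Lebesgue measure at most $C\zeta$, for an absolute constant $C$. Moreover, for all $t$,*
$$\mathbb Q(\mathcal A_\rho\cap\mathcal A_{X_t})\ge\mathbb Q(\mathcal A_\rho)^2>0.$$

*Proof.* By the spectral theorem, $\Sigma_x(z)-\Sigma_x(0)=z\int(s-z)^{-1}m(ds)$ for a positive measure $m$ of mass $\Sigma_x(0)$. The first claim is the weak $L^1$ inequality for Cauchy transforms.

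By (3), adding a constant $D>0$ to $\beta_y$ for all $y\in N_\rho$ produces a law that is absolutely continuous with respect to $\mathbb P$. After this change, $\Sigma_\rho(0)\le W^2\Delta/(2D)$. So $\mathbb Q(\mathcal A_\rho)>0$. The remaining inequality holds because the semigroup of the environment process is self-adjoint. ∎

*Proof of Theorem 1.* By ergodicity, it is enough to refute (P) and (S) for each $\varepsilon$. Assume one of them, and choose constants in the following order.

1. Take $r\in(0,1]$ with $C_0(r/\varepsilon)^2\le c_0r/4$.
2. By Lemma 1, take $h$ so small that Proposition 1 applies, $\lambda=h/M<r$, and
$$\frac{4h}{c_1}=\frac4{c_1}\sqrt{hM}\sqrt\lambda\le\frac{c_0}{16}\sqrt{r\lambda}.$$
3. Take $\alpha>0$ with $(2+3C_0)\alpha<\frac{c_0}{16}\sqrt{r\lambda}$.
4. By Lemma 6, take $K$ such that the set where $|G(x,y;E)|>K$ for some $x,y\in\{\rho,X_t\}$ always has $\varpi$-measure at most $\alpha$.
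5. By Lemma 7, take $\zeta$ such that on $\mathcal A_\rho\cap\mathcal A_{X_t}$, the energies not admissible at $\rho$ or at $X_t$ have $\varpi$-measure at most $\alpha$.

By Proposition 2 and dominated convergence, w.h.p. the set of $E\in(0,\varepsilon)$ for which $\mathcal B_t(E)$ occurs has $\varpi$-measure at most $\alpha$. By Lemma 7, for large $t$ there is positive probability that this event, $\mathcal A_\rho\cap\mathcal A_{X_t}$, the conclusions of Proposition 1, and $|X_t|\ge vt/2$ all hold. In that case
$$\varpi\{E\ge0:u_t(E)>\alpha\}\le(r/\varepsilon)^2\ell+3\alpha.$$
By Proposition 1(c), $u_t(E)\le C_0+|X_t|^{-1}\log^+|G(\rho,X_t;E)|$. By Lemma 6, the $\varpi$-integral of the last term is at most $\alpha$ for large $t$. Using Proposition 1(b) on the line, we obtain
$$u_t(-\lambda)\le\int u_t\,d\varpi\le-\frac{c_0r}2\ell+C_0\frac{r^2}{\varepsilon^2}\ell+(2+3C_0)\alpha<-\frac{c_0}{16}\sqrt{r\lambda}.$$
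This contradicts Proposition 1(a). ∎

## 4 Phase transition on Galton-Watson trees

### 4.1 The transient case

Let $T^*$ be the unimodular Galton-Watson tree. Its root has $k+1$ neighbours with probability proportional to $q_k/(k+1)$, and each neighbour carries an independent copy of $T$. Conditioned to be infinite, $T^*$ is ergodic and has mean degree larger than $2$; see [21]. It is of course hyperbolic.

By [7, Corollary 1], the VRJP on a tree is a walk among conductances built from i.i.d. variables along the branches. It is recurrent exactly when it is recurrent on the subtree of every child of the root. Hence, if $b\mu>1$, Theorem A and the zero-one law for inherited properties show that it is a.s. transient on $\{T\text{ infinite}\}$, and thus on $T^*$. Theorem 1 then applies to $T^*$.

Removing the root is a finite rank perturbation, so it preserves the absolutely continuous spectrum. By (1), it leaves independent branches, each carrying the operator of $T$ up to a change of the potential at one site. Let $p$ be the probability that the operator of $T$ has no absolutely continuous spectrum in $(0,\varepsilon)$. Then $p<1$ and $p=\sum_kq_kp^k$. So $p$ is the extinction probability, which proves Theorem 2(1).

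### 4.2 The recurrent case

Assume $b\mu\le1$. Let $(A_x)_{x\ne\rho}$ be i.i.d. copies of $A$, as in [7], and let $\gamma$ be an independent Gamma$(1/2,1)$ variable. We have
$$\mathbb E\,e^{-\frac W2(sA+s'/A)}=(1+s')^{-1/2}e^{-W(\sqrt{(1+s)(1+s')}-1)}.$$
By (1), the potential can therefore be realized as
$$2\beta_x=\frac W{A_x}+W\sum_yA_y\quad(x\neq\rho),\qquad2\beta_\rho=2\gamma+W\sum_yA_y,$$
where the sums run over children.

Let $T_x$ be the subtree at $x$. Put $\Gamma_x=W(H_{T_x}-z)^{-1}(x,x)$ and $D_x=A_x-\Gamma_x$ for $x\ne\rho$, and $Z_x=-z/W+\sum_yD_y$, summing over the children of $x$. Then
$$\Gamma_x=\frac{A_x}{1+A_xZ_x},\qquad D_x=A_x\Gamma_xZ_x,\qquad\varphi_\rho(x)=\prod_{\rho<y\le x}\Gamma_y.\tag{8}$$
All the $Z_x$ have the same law, that of a variable $Z$, and $Z_x$ is independent of $A_x$.

Under $\tilde{\mathbb E}$, let $A$ have its law biased by $\sqrt A/\mu$. Then $\log A$ has a symmetric density proportional to $e^{-W\cosh s}$. Independently, let $\sigma=-z/W+\sum_{i<k^*}D_i$, where $k^*$ has the size-biased offspring law and $D_1,D_2,\dots$ are i.i.d. copies of $D_x$. For functions on $\mathbb C$, define
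$$\mathcal Tg(s)=\tilde{\mathbb E}\Big[|1+As|^{-1/2}\,g\Big(\frac{A^2s}{1+As}+\sigma\Big)\Big].$$
Following the recursion from $x$ up to the root, the many-to-one formula gives
$$\mathbb E\sum_{|x|=n}|\varphi_\rho(x)|^{1/2}=(b\mu)^n\,\mathbb E\,\mathcal T^n1(Z)\le\|\mathcal T^n1\|_\infty.\tag{9}$$
The following one dimensional estimate is proved in Appendix B.

**Lemma 8.** *There are $\delta_1,C>0$ such that, if $\mathbb E|\sigma|^{1/4}\le\delta_1$, then $K:=\|\sum_n\mathcal T^n1\|_\infty\le C|z|^{-1/8}$.*

*Proof of Theorem 2(2).* Let $N(z)=\mathbb E|Z|^{1/4}$, a continuous function on $\mathbb C\setminus[0,\infty)$. Since $\log A$ has a bounded density under $\tilde{\mathbb E}$, (8) gives $\mathbb E|D_x|^{1/4}\le CN(z)$. So there is $\delta_2>0$ such that Lemma 8 applies when $|z|\le\delta_2$ and $N(z)\le\delta_2$.

In that case $U=\sum_n\mathcal T^n1$ satisfies $\mathcal TU=U-1\le(1-1/K)U$. Thus $\|\mathcal T^n1\|_\infty\le K(1-1/K)^n$. With $\Pi_x=\prod_{\rho<y\le x}A_y$, iterating (8) gives
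$$Z_\rho=-\frac zW\sum_{|x|<n}\Pi_x\varphi_\rho(x)+\sum_{|x|=n}\Pi_x\varphi_\rho(x)Z_x.$$
We have $\mathbb E\sum_{|x|=n}\Pi_x^{1/2}\le1$ and $\mathbb E|Z|^{1/2}<\infty$. Apply the Cauchy-Schwarz inequality and (9), and let $n\to\infty$:
$$N(z)\le C|z|^{1/4}K^{3/2}\le C|z|^{1/16}.$$
So for small $\varepsilon$, on the connected set $\{|z|<\varepsilon\}\setminus[0,\infty)$, the bound $N\le\delta_2$ implies $N\le\delta_2/2$.

To start this bootstrap, note that $Z(-\lambda)\ge0$, by induction on truncated trees, and that $Z(-\lambda)$ decreases to $Z(0)$ as $\lambda\downarrow0$. We have $1/G(\rho,\rho;0)=2\gamma+WZ_\rho(0)$. By Theorem A, $\psi=0$, so by (3) this variable has the same law as $2\gamma$. Hence $Z(0)=0$ and $N(-\lambda)\to0$. It follows that $N\le\delta_2/2$ on the whole slit disc.

By (9), $\mathbb E\|\varphi_\rho(E+i\delta)\|^{1/2}$ is then bounded as $\delta\downarrow0$, for each $E\in(0,\varepsilon)$. So the norm stays bounded a.s., and the same is true in every subtree. For any $x$, the vector $G(\cdot,x;z)$ is a multiple of the corresponding subtree vector on each of the finitely many subtrees hanging off the path from $\rho$ to $x$. The coefficients have finite boundary values a.e. Thus, a.s., $\sup_\delta\|G(\cdot,x;E+i\delta)\|<\infty$ for a.e. $E\in(0,\varepsilon)$.

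By the Simon-Wolff theorem [20], this condition makes the spectral measure of $\mathbf 1_x$ pure point in $(0,\varepsilon)$ for Lebesgue-a.e. value of $\beta_x$. By (3), this holds a.s., for all $x$. ∎

## Appendix A. Proofs of the results on the ground state

*Proof of Lemma 1.* By (3), $\psi(x)$ is conditionally inverse Gaussian with mean $1$. So $\mathbb E[\psi(x)\mid\mathcal G]=1$, and $\psi_U(x)\to\psi(x)$ in $L^1$ for a.e. graph. (For uniform integrability on trees and on $\mathbb Z^d$, see [15].)

Let $\tau_x\ge0$ be i.i.d. with $\mathbb Ee^{-s\tau_x}=e^{-h(\sqrt{1+s}-1)}$. Put $\tilde\beta=\beta+\tau$ and $\tilde H=H+2\tau$. By (1), $\tilde\beta_U$ has law $\nu_U^{\eta^U+h}$. Differentiating (1) in $\eta(x)$ gives
$$\int(H_U^{-1}\eta)(x)\,e^{-\langle s,\beta\rangle}d\nu_U^\eta=\sqrt{1+s_x}\int e^{-\langle s,\beta\rangle}d\nu_U^\eta.$$
Hence $\psi_U(x)$ and $f_U(x):=\tilde H_U^{-1}(\eta^U+h)(x)$ have the same integral against every $e^{-\langle s,\tilde\beta\rangle}$. That is, $f_U=\mathbb E[\psi_U\mid\mathcal G,\tilde\beta_U]$, a simple instance of the convex ordering of [14].

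Therefore $f_U$ converges in $L^1$ to $f:=\mathbb E[\psi\mid\mathcal G,\tilde\beta]>0$. In the limit $\tilde Hf=h$, so $Hf\le h$. Jensen's inequality for $y\mapsto(1-y/2a)_+$ gives the bound on $\mathbb P(f(\rho)\le a)$.

The variable $f_U(x)$ is conditionally inverse Gaussian with mean $1$ and shape at least $h$. By Fatou's lemma, $\mathbb Ef(\rho)^3\le1+3/h+3/h^2\le7/h^2$. For every $D>0$, the Cauchy-Schwarz inequality then gives
$$hM\le hD+\big(7\,\mathbb E[f(\rho);f(\rho)>D]\big)^{1/2}.$$
As conditional expectations of $\psi(\rho)$, the variables $f(\rho)$ are uniformly integrable in $h$. So $hM\to0$. ∎

*Proof of Lemma 2.* We use the peeling procedure of Benjamini, Lyons and Schramm [5]. Let $\mathcal K_0=\{x:1/D\le\psi(x)\le D\}$. Choose $D$ and $\kappa_0>0$ such that $2\kappa_0+2\Delta\mathbb P(\rho\notin\mathcal K_0)<\iota$.

Given $\mathcal K_j$, perform an independent site percolation of parameter $1/2$ on it. Obtain $\mathcal K_{j+1}$ by deleting every finite open cluster $F$ with fewer than $\kappa_0|F|$ edges to $\mathcal K_j\setminus F$. Let $\mathcal K=\bigcap_j\mathcal K_j$. A.s. every finite $F\subset\mathcal K$ has at least $\kappa_0|F|$ edges to $\mathcal K\setminus F$. Otherwise one of its components would be deleted with probability bounded below at every late stage.

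If $\mathcal K$ were a.s. empty, the deleted clusters and the singletons outside $\mathcal K_0$ would partition $V$ into finite sets. By mass transport, this partition would cut on average at most $2\kappa_0+2\Delta\mathbb P(\rho\notin\mathcal K_0)<\iota$ edges at $\rho$. This contradicts non-amenability, so $\mathbb P(\rho\in\mathcal K)>0$.

Finally, for finitely supported $g$, Cheeger's inequality on $\mathcal K$ gives
$$\langle\psi g,H\psi g\rangle=W\sum_{\{x,y\}:\,x\sim y}\psi(x)\psi(y)(g(x)-g(y))^2\ge\frac{W\kappa_0^2}{2\Delta D^4}\sum_{x\in\mathcal K}\psi(x)^2g(x)^2.\qquad∎$$

*Proof of Lemma 3.* Any $n/2$ vertices contain $n/(2\Delta+2)$ mutually non-adjacent ones, at which the $\beta_y$ are independent. Take $D$ large. A union bound and the Borel-Cantelli lemma show that a.s., for large $n$, every self-avoiding path of $n$ vertices from $\rho$ has at least $n/2$ vertices with $2\beta_y\le D$.

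Now expand $G(\rho,x;-r)$ as a sum over paths from $\rho$ to $x$, with a factor $W$ for each step and a factor $(2\beta_y+r)^{-1}$ for each visit to $y$. Replacing $r/2$ by $r$ decreases every factor. At a vertex with $2\beta_y\le D$, it multiplies the factor by at most $1-r/(2D+2)$. Each path contains a self-avoiding path of $|x|$ vertices from $\rho$, so the lemma holds with $c_0=1/(4D+4)$. ∎

## Appendix B. Proof of the one dimensional estimate

*Proof of Lemma 8.* Write $\Phi(A,s)=A^2s/(1+As)$, $\ w=|1+As|^{-1/2}$ and $s'=\Phi(A,s)+\sigma$. Constants do not depend on $z$. Since $\log A$ has a bounded density and $A$ has all moments,
$$\sup_s\tilde{\mathbb E}w^{3/2}\le C,\qquad\tilde{\mathbb E}w\le1+C|s|\quad\text{for }|s|\le1.\tag{10}$$

*Step 1: cancellations are avoidable.* There are $c_2,p_0\in(0,1)$ such that, for all $s,\xi\in\mathbb C$ and under both laws of $A$,
$$\mathbb P\big(A\in[1,6],\ |\Phi(A,s)+\xi|\ge c_2|\xi|\big)\ge p_0.\tag{11}$$
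Indeed, for $s,\xi\neq0$, the expression $1/\Phi(a,s)+1/\xi$ is a quadratic polynomial in $1/a$ with constant term $1/\xi$. By Lagrange interpolation, it cannot be much smaller than $1/|\xi|$ at a point of each of $[1,2]$, $[3,4]$ and $[5,6]$. So for small $c_2$ the inequality holds on one of these whole intervals.

Applying (11) to the terms of $\sigma$ in turn gives $\mathbb P(|\sigma|\ge c_2^\Delta|z|/W)\ge p_0^\Delta$. For a small constant $\epsilon_0<p_0^\Delta$, choose $t_*$ such that
$$\mathbb P(|\sigma|>\epsilon_0t_*)\le\epsilon_0\le\mathbb P(|\sigma|\ge\epsilon_0t_*).$$
Then $t_*\ge c|z|$, and $t_*$ is as small as we wish if $\delta_1$ is small.

*Step 2: small values.* Let
$$g(s)=1-\tfrac12\min\{\max(|s|,t_*),1\}^{1/8}\in[\tfrac12,1].$$
For $|s|\le t_*$, $g$ is maximal at $s$, so (10) gives $\mathcal Tg(s)\le g(s)+Ct_*$.

By symmetry of $\log A$, we can fix $B$ such that $\tilde{\mathbb E}[A^{1/4};1/B\le A\le B]>1$. Let $t_*\le|s|<t_0$. On the event $\{1/B\le A\le B,\ |\sigma|\le\epsilon_0t_*\}$,
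$$w\ge1-Bt_0,\qquad|s'|\ge A^2|s|(1-Bt_0-\epsilon_0B^2).$$
If $\epsilon_0$ and $t_0$ are small enough, it follows that $\tilde{\mathbb E}[w\min(|s'|,1)^{1/8}]\ge(1+c)|s|^{1/8}$. With (10), and after decreasing $t_0$,
$$\mathcal Tg(s)\le g(s)-c'|s|^{1/8}\qquad(t_*\le|s|<t_0).$$

*Step 3: large values.* We claim that for some $m_0$, and for $\delta_1$ small, $\mathcal T^{m_0}1\le1/4$ on $\{|s|\ge t_0\}$.

If $\sigma=0$, the product of $m$ successive weights equals $|1+sQ_m|^{-1/2}$, where $Q_m=\sum_{k\le m}A_1^2\cdots A_{k-1}^2A_k$. The symmetric walk $\sum_k\log A_k$ is recurrent, so $Q_m\to\infty$ a.s. Also $\log Q_m$ has a density bounded uniformly in $m$, because $\partial\log Q_m/\partial\log A_1\ge1$. Hence these products are bounded in $L^{3/2}$, uniformly in $m$ and $s$. For some $m_0$, their mean is then at most $1/8$ for all $|s|\ge t_0$.

Now let $\sigma\to0$ in probability, and let the starting point converge to some $s\in\{|s|\ge t_0\}\cup\{\infty\}$. The product of $m_0$ weights converges in probability to $|1+sQ_{m_0}|^{-1/2}$, and it is bounded in $L^{3/2}$ by (10). The claim follows by compactness.

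*Step 4: conclusion.* Let $\mathcal U$ act as $\mathcal T$ at points $|s|<t_0$, and as $\mathcal T^{m_0}$ elsewhere. With $\chi=\mathbf 1_{\{|s|\ge t_*\}}$, Steps 2 and 3 give
$$\mathcal Ug\le g+Ct_*-ct_*^{1/8}\chi.$$

We also have $\chi+\mathcal U\chi+\mathcal U^2\chi\ge c$. Indeed, from $|s|<t_*$, the choice of $t_*$ and (11) give $|s'|\ge c_2\epsilon_0t_*$ with probability at least $\epsilon_0p_0$. If $|s'|<t_*$, one more step, with $A$ in a fixed interval of large values and $|\sigma|\le\epsilon_0t_*$, reaches modulus at least $t_*$. For small $t_*$, the weights of these steps are at least $1/2$.

Since $\mathcal U1\le C$, we get, for small $t_*$,
$$\mathcal U^3g\le g+Ct_*-ct_*^{1/8}\le(1-c't_*^{1/8})\,g.$$
So $\sum_j\mathcal U^j1\le Ct_*^{-1/8}$. Each step of $\mathcal U$ consists of at most $m_0$ steps of $\mathcal T$, whence
$$\sum_n\mathcal T^n1\le C\sum_j\mathcal U^j1\le C|z|^{-1/8}.\qquad∎$$

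## References

[1] M. Aizenman, S. Warzel. Resonant delocalization for random Schrödinger operators on tree graphs. *J. Eur. Math. Soc.* 15 (2013).

[2] M. Aizenman, S. Warzel. Boosted Simon-Wolff spectral criterion and resonant delocalization. arXiv:1412.3681.

[3] A.-L. Basdevant, A. Singh. Continuous-time vertex reinforced jump processes on Galton-Watson trees. *Ann. Appl. Probab.* 22 (2012).

[4] S. Becker, I. Oltman. Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum. arXiv:2609.20798.

[5] I. Benjamini, R. Lyons, O. Schramm. Percolation perturbations in potential theory and random walks. In *Random Walks and Discrete Potential Theory*, Cambridge Univ. Press, 1999.

[6] I. Benjamini, O. Schramm. Every graph with a positive Cheeger constant contains a tree with a positive Cheeger constant. *Geom. Funct. Anal.* 7 (1997).

[7] X. Chen, X. Zeng. Speed of vertex reinforced jump process on Galton-Watson trees. arXiv:1511.01880.

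[8] A. Collevecchio, X. Zeng. A note on recurrence of the vertex reinforced jump process and fractional moments localization. arXiv:1804.02739.

[9] M. Disertori, V. Rapenne, C. Rojas-Molina, X. Zeng. Phase transition in the integrated density of states of the Anderson model arising from a supersymmetric sigma model. arXiv:2211.10268.

[10] A. Klein. Extended states in the Anderson model on the Bethe lattice. *Adv. Math.* 133 (1998).

[11] G. Letac, J. Wesołowski. Multivariate reciprocal inverse Gaussian distributions from the Sabot-Tarrès-Zeng integral. *J. Multivariate Anal.* 175 (2020).

[12] R. Lyons, R. Pemantle. Random walk in a random environment and first-passage percolation on trees. *Ann. Probab.* 20 (1992).

[13] OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, 2026.

[14] R. Poudevigne. Monotonicity and phase transition for the VRJP and the ERRW. *J. Eur. Math. Soc.* 26 (2024).

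[15] V. Rapenne. About the asymptotic behaviour of the martingale associated with the vertex reinforced jump process on trees and $\mathbb Z^d$. arXiv:2207.12683.

[17] C. Sabot, P. Tarrès. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. *J. Eur. Math. Soc.* 17 (2015).

[18] C. Sabot, P. Tarrès, X. Zeng. The vertex reinforced jump process and a random Schrödinger operator on finite graphs. *Ann. Probab.* 45 (2017).

[19] C. Sabot, X. Zeng. A random Schrödinger operator associated with the vertex reinforced jump process on infinite graphs. *J. Amer. Math. Soc.* 32 (2019).

[20] B. Simon, T. Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. *Comm. Pure Appl. Math.* 39 (1986).

[21] D. Aldous, R. Lyons. Processes on unimodular random networks. *Electron. J. Probab.* 12 (2007).
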